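\documentclass[10pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{mainlemma}{Main Lemma}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{claim}{Claim}
\def\RR{\mathbb{R}}
\def\CC{\mathcal{C}}
\def\Res{\mathcal{R}}
\def\eps{\varepsilon}
\def\ang{\measuredangle}
\def\ls{\lesssim}
\def\id{\mathrm{id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Zero Lyapunov exponents for generic Riemannian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the geodesic flow of a generic $C^2$ Riemannian metric on a closed surface either is Anosov or has zero Lyapunov exponents Liouville-almost everywhere. In particular, generic $C^2$ metrics on the sphere and on the torus have zero Liouville entropy. The same dichotomy holds within each smooth conformal class, and for generic $C^2$ potentials at a fixed energy above their maximum.
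\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected smooth surface, and let $\mathcal M$ be the Baire space of $C^2$ Riemannian metrics on $M$, with the $C^2$ topology. The geodesic flow $f_g^t$ of $g\in\mathcal M$ is of class $C^1$ and preserves the Liouville measure $\mu_g$. Its largest Lyapunov exponent
\[
\lambda_g(x)=\lim_{t\to+\infty}\frac1t\log\|Df_g^t(x)\|\ge0
\]
is defined for $\mu_g$-a.e.\ unit vector $x$. We prove:

\begin{thmA}
For every $g$ in a residual subset of $\mathcal M$, either the geodesic flow of $g$ is Anosov or $\lambda_g=0$ almost everywhere.
\end{thmA}

For $C^1$ area preserving diffeomorphisms, this dichotomy was announced by Ma\~n\'e \cite{Mane} and proved by Bochi \cite{Bochi}. It has been extended to incompressible three-dimensional flows \cite{Bessa,AB} and, by Bessa and Lopes Dias \cite{BD}, to Hamiltonians with two degrees of freedom. For higher dimensions see \cite{BV,ACW}. These results use perturbations with small support in phase space. They do not apply to Riemannian metrics, since a change of metric near a point affects the geodesics through that point in every direction.

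The closest earlier results for metrics concern closed orbits. Contreras and Mazzucchelli \cite{CM} proved that, $C^2$-generically, a surface has an Anosov geodesic flow or an elliptic closed geodesic. Knieper and Schulz \cite{KS} showed that $C^2$-stably ergodic geodesic flows of surfaces are Anosov. Neither result excludes a chaotic region of positive measure.

No geodesic flow is Anosov when $\chi(M)\ge0$ \cite{Kl}. On these surfaces, Theorem~A and Ruelle's inequality show that \emph{a generic $C^2$ metric has zero Liouville entropy}. By contrast, the topological entropy is positive on a $C^2$ open and dense set of smooth metrics on the sphere \cite{CP}. The sphere also carries smooth metrics with positive Liouville entropy \cite{Donnay}, even close to the round one \cite{Round}. By Theorem~A and Proposition~\ref{p.cont}, each of them is a $C^2$ limit of smooth metrics whose Liouville entropy tends to zero.

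All our perturbations are conformal, which gives a second result.

\begin{thmB}
Fix a smooth metric $g_1$ on $M$. The dichotomy of Theorem~A holds for $e^{2u}g_1$, for every $u$ in a residual subset of $C^2(M)$. Given $e_0\in\RR$, it also holds for the flow of the Hamiltonian $\frac12|p|_{g_1}^2+\mathcal V$ on the level $e_0$, for every $\mathcal V$ in a residual subset of $\{\mathcal V\in C^2(M);\ \max \mathcal V<e_0\}$.
\end{thmB}

The central idea is that of \cite{Mane,Bochi}: without uniform hyperbolicity one can send the expanding direction to the contracting one, and this cancels the growth along a whole tower. The new difficulty is that the directions must be matched with exponential precision on a set of positive measure, while each perturbation changes the directions to be matched. We use a convergent iteration, in which every correction has side effects much smaller than the error it removes.

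We do not know whether Theorem~A holds in the $C^3$ topology, or what replaces it in higher dimensions.

\section{Preliminaries}

We identify all unit tangent bundles with the bundle $\pi:S\to M$ of tangent rays, and write $-x$ for the ray opposite to $x$. Liouville measures are not normalized. The following numbers are fixed throughout:
\[
\eta=10^{-6},\qquad \kappa=10^{-4},\qquad \gamma=10^{-3},\qquad N=10^4 .
\]

\subsection{Lyapunov exponents near a point of continuity}

Let $A_g^t(x)\in\mathrm{SL}(2,\RR)$ be the fundamental matrix of the Jacobi equation $J''+K_gJ=0$ along the geodesic of $x$. It is continuous in $(g,x,t)$, and its norm is comparable to $\|Df^t_g(x)\|$. Put $\mathrm L(g)=\|\lambda_g\|_{L^2(\mu_g)}$. Let $\mathcal E(g,g',C)$ be the set of points $x$ such that
\[
\big|\log\|A_g^t(x)\|-t\lambda_{g'}(x)\big|>\tfrac12\eta t+\log C\quad\text{for some }t\ge0 .
\]

\begin{proposition}\label{p.cont}
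The function $\mathrm L$ is upper semicontinuous. If it is continuous at $g_*$, then $\lambda_g\to\lambda_{g_*}$ in $L^2$ as $g\to g_*$. Moreover, for each $\eps>0$ there is then $C_0$ such that $\mu_{g'}(\mathcal E(g,g',C_0))<\eps$ for all $g,g'$ close enough to $g_*$.
\end{proposition}

\begin{proof}
Let $\varphi_{g,s}=s^{-1}\log\|A_g^s\|$. By subadditivity, $\mathrm L(g)=\inf_s\|\varphi_{g,s}\|_{L^2}$, which gives the semicontinuity. The measure $\lambda_g\mu_g$ is invariant, so $\int\varphi_{g,s}\lambda_g\,d\mu_g\ge\mathrm L(g)^2$. Hence
\[
\|\varphi_{g,s}-\lambda_g\|_{L^2}^2\le\|\varphi_{g,s}\|_{L^2}^2-\mathrm L(g)^2 .
\]
The right side is as small as we wish if we fix a large $s$ and then take $g$ near $g_*$. This proves the convergence.

The process
\[
D_j=\sum_{i<j}\varphi_{g,s}\circ f_g^{is}-s^{-1}\log\|A_g^{js}\|
\]
is nonnegative and superadditive, and $\sup_jj^{-1}\int D_j=\int(\varphi_{g,s}-\lambda_g)$. The maximal inequality for such processes \cite{AK} bounds the measure of $\{\sup_jD_j/j>a\}$ by a constant times $a^{-1}\int(\varphi_{g,s}-\lambda_g)$. Apply also the usual maximal inequality to $\varphi_{g,s}-\lambda_g$. Outside a set of small measure we get $|\log\|A_g^{js}\|-js\lambda_g|\le\eta js/4$ for all $j$, and $|\lambda_g-\lambda_{g'}|\le\eta/4$. The constant $C_0$ accounts for intermediate times.
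\end{proof}

Theorem~A reduces to the next statement.

\begin{proposition}\label{p.main}
For every $K_0$ there is $c>0$ with the following property. Let $g_0$ be a smooth non-Anosov metric with $|K_{g_0}|\le K_0$, and let $Z=\{|\lambda_{g_0}-1|\le\eta/2\}$. Given $C_0\ge1$ and $0<\eps_0<1$, there is $u\in C^\infty(M)$ with $\|u\|_{C^2}<\eps_0$ and
\[
\mu_{g_0}\big(\mathcal E(e^{2u}g_0,g_0,C_0)\big)\ge c\,\mu_{g_0}(Z).
\]
\end{proposition}

Indeed, the Anosov metrics form an open set, so the continuity points of $\mathrm L$ outside its boundary form a residual set. Suppose that one of them, $g_*$, is not Anosov and has $\mathrm L(g_*)>0$. After rescaling, $1$ belongs to the essential range of $\lambda_{g_*}$. The smooth metrics $g_0$ near $g_*$ are not Anosov, have uniformly bounded curvature, and have $\mu_{g_0}(Z)$ bounded below. The two propositions then contradict each other.

\subsection{Avoiding hyperbolic sets and fast recurrence}

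Until the end of section~\ref{s.proof} we fix $g_0,C_0,\eps_0$ as in Proposition~\ref{p.main}. We omit the subscript $g_0$ and assume $\mu(Z)>0$. The $C^j$ norm is written $\|\cdot\|_j$.

Let $X,H,V$ be the geodesic, horizontal and vertical vector fields on $S$. They are orthonormal for the Sasaki metric, which we use for distances. (If $M$ is not orientable, $H$ and $V$ are defined up to a common sign; this will not matter.) Let $\xi$ be the plane spanned by $H,V$, with area form $\omega(H,V)=1$. The geodesic flow $f_u^t$ of $e^{2u}g_0$ is generated by
\[
X_u=e^{-u}\big(X+(Hu)V\big).
\]
It preserves $\xi$, the form $e^u\omega$ on $\xi$, and the measure $e^{2u}\mu$. Its Jacobi cocycle $A_u^t$ is the matrix of $Df_u^t|_\xi$ in the frame $(H,V)$ whenever both ends of the segment lie off $\supp u$. The Oseledets lines of $f^t$ are denoted $E^u,E^s\subset\xi$.

Fix $\psi\in C_c^\infty(-1,1)$ with $\int\psi=0$ and $\psi(y)=-y^2/2$ near $0$. Let $\eps_1=\eps_0/(10\|\psi\|_2)$. The next lemma replaces the exchange of directions in \cite{Bochi}; the spectral argument goes back to Johnson \cite{Johnson}.

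\begin{lemma}\label{l.swap}
For a.e.\ $x\in Z$, every large $m$ and every finite set $F\subset\RR$, there is $\chi\in C_c^\infty((1,m)\setminus F)$ with $|\chi|\le\eps_1$ such that the equation $J''+(K(\pi f^tx)+\chi(t))J=0$ carries $E^u(x)$ to $E^s(f^mx)$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the compact invariant set of points along whose orbit
\[
\|y''+Ky\|_{L^2}\ge\tfrac12\eps_1\|y\|_{L^2}\quad\text{for all }y\in C_c^\infty(\RR).
\]
These orbits have no nonzero bounded Jacobi field. Otherwise, cutting it off at scale $R$ would make the left side $O(R^{-1/2})$. The flow on the support of $\mu|_\Lambda$ is chain recurrent, and over a chain recurrent set the absence of bounded solutions implies hyperbolicity \cite{Selgrade}. A hyperbolic set of a smooth non-Anosov volume preserving flow on a closed connected three-manifold has zero volume \cite{AB,BD}. Thus $\mu(\Lambda)=0$.

For a recurrent $x\notin\Lambda$ and large $m$, the inequality fails for some $y$ supported in $(1,m)$. Consider the self-adjoint operator $-d^2/dt^2-K$ on $[1,m]$ with boundary conditions $E^u(f^1x)$ and $E^s(f^mx)$. It has an eigenvalue in $(-\eps_1/2,\eps_1/2)$. For the potential $K+s$, the lifted angle of the image of $E^u(f^1x)$ is strictly monotone in $s$. So it crosses $E^s(f^mx)$ as $s$ runs over $[-\eps_1,\eps_1]$. The crossing persists for $K+s\chi_0$ if $0\le\chi_0\le1$ is $L^1$-close to $1$. Choose such a $\chi_0\in C_c^\infty((1,m)\setminus F)$ from a fixed countable family.
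\end{proof}

\begin{lemma}\label{l.rec}
For a.e.\ $x\in Z$ and all large $|t|$, we have $\dist(f^tx,\pm x)\ge e^{-\eta|t|}$.
\end{lemma}

\begin{proof}
Take a short strong stable curve through a typical $x_0\in Z$. If a point $x$ of it violates the inequality for some $t\in[j,j+1]$, then $x$ lies within $O(e^{-\eta j})$ of one of the orbit segments $\pm f^{[j,j+1]}x_0$. The curve is transverse to the flow, so these points have total length $O(e^{-\eta j})$. Now use the Borel--Cantelli lemma and the absolute continuity of the conditional measures of $\mu$ on stable curves \cite{BP}. For $t<0$ use unstable curves.
\end{proof}

\subsection{Fixing coordinates and constants}

Fix a geodesic triangulation of $M$, so fine that every geodesic meets its $1$-skeleton in each time interval of length $1/2$. Almost every geodesic segment has finitely many self-intersections and meets the skeleton finitely many times, and none of these events occurs at time $0$. Also, $E^u(x)\ne\RR V$ a.e., since zeros of Jacobi fields are isolated.

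We can therefore choose $m$, a small $\rho>0$, and $E\subset Z$ with $\mu(E)\ge0.99\mu(Z)$, such that the following hold for $x\in E$, with constants uniform on $E$.

\begin{itemize}
\item[(E1)] $\big|\log\|A^t(x)\|-|t|\big|\le\eta|t|+O(1)$ for $t\in\RR$. The line $E^u(x)$ makes angles at least $\rho$ with $E^s(x)$ and with $V$. The density of $Z$ in $B(x,r)$ tends to $1$ uniformly as $r\to0$.
\item[(E2)] Call $\CC(x)=\{\pm f^tx;\ -\frac12\le t\le m\}$ the \emph{core} of $x$. For $t\notin(-1,m+1)$, $\dist(f^tx,\CC(x))\ge \mathrm{const}\cdot e^{-\eta|t|}$.
\item[(E3)] Lemma~\ref{l.swap} provides $\chi_x$ with $\|\chi_x\|_N=O(1)$. For $t\in[-\rho,\rho]\cup\supp\chi_x$, the point $\pi f^tx$ is at distance at least $5\rho$ from the skeleton and from the other branches of the arc $\pi f^{[-2,m+2]}x$.
\end{itemize}

We use Fermi coordinates $(t,y)$ along this arc, and call $\{|t|,|y|\le\rho\}$ the \emph{box} of $x$. An orbit segment is \emph{free} if it has length at most $4$ and both ends project within $2\rho$ of the skeleton.

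A parameter $\delta>0$ will tend to zero. The constants in $\ls$, $\asymp$ and $O(\cdot)$ may depend on everything fixed above, and on a constant $C$ appearing in the hypotheses. They never depend on $\delta$ or on the indices $i,k$ below. The letter $K_*$ denotes constants depending \emph{only} on $K_0$.

We will use two standard inequalities. If $\|u\|_2\ls1$ and $|t|\ls1$, then $\|f_u^t\|_j\ls1+\|u\|_{j+1}$; the corresponding bound holds for a composition of two such maps. Next, suppose that on a ball of radius $\ell^{1+\gamma}$ we have $|\varphi|\ls\ell^a$, where $a\le5$, and $\|\varphi\|_j\ls\ell^{-j-2}$ for some $9000\le j\le N$. Interpolation on that ball gives
\begin{equation}\label{e.int}
|D^i\varphi|\ls\ell^{a-(1+\gamma)i},\qquad i\le3 .
\end{equation}

\subsection{Comparing nearby orbits}

A point $z$ is \emph{$(C,\tau)$-pinched} for $u$ if
\[
C^{-1}e^{(1-\eta)t}\le\|A_u^t(z)\|\le Ce^{(1+\eta)t}\quad\text{for }0\le t\le\tau .
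\]
Let $\nu(z,\tau)$ be a unit vector most contracted by $A_u^\tau(z)$. Angles are always angles between lines. The following estimates are of a kind familiar from Pesin theory; compare \cite{Ruelle}.

\begin{lemma}\label{l.comp}
Let $\|u\|_2\le1$ and let $z$ be $(C,\tau)$-pinched. Take times $0=t_0<\dots<t_J\le\tau$ with gaps in $[1,4]$ and $\tau-t_J\le4$. Put $z_j=f_u^{t_j}z$ and $F_j=f_u^{t_{j+1}-t_j}$. Let $A_j$ be the Jacobi matrices of these steps, and $A^{(j)}=A_{j-1}\cdots A_0$. Let $B_j\in\mathrm{SL}(2,\RR)$ be bounded, with products $B^{(j)}$, and put $\Delta_j=\sum_{i<j}e^{4\eta t_i}\|B_i-A_i\|$.
\begin{itemize}
\item[(a)] $|A_u^t\nu(z,\tau)|\ls e^{-(1-3\eta)t}$ for $t\le\tau$. Two unit vectors satisfying this bound at time $t$ make an angle $O(e^{-1.9t})$.
\item[(b)] If $\Delta_j\le1$, then $\|B^{(j)}-A^{(j)}\|\ls\Delta_j\|A^{(j)}\|$.
\item[(c)] Suppose that points $\exp_{z_j}v_j$ satisfy $|v_0|\ls d$ and
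\[
|v_{j+1}-DF_jv_j|\ls e^{\eta t_j}|v_j|^2+d,\qquad \|B_j-A_j\|\ls e^{\eta t_j}|v_j|+d' .
\]
As long as $de^{(1+6\eta)t_j}$ is below a small constant,
\[
|v_j|\ls d\|A^{(j)}\|,\qquad\Delta_j\ls de^{(1+6\eta)t_j}+d'e^{4\eta t_j}.
\]
For any size of $d$, a unit vector $\nu'$ with $|B^{(j)}\nu'|\ls e^{-(1-3\eta)t_j}$ for all $j\le J$ satisfies $\ang(\nu(z,\tau),\nu')\ls d+d'+e^{-1.9\tau}$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $A^t=A_u^t(z)$ and $\nu_t=\nu(z,t)$. For $|t-t'|\le4$ we have $\|A^{t'}\|\sin\ang(\nu_t,\nu_{t'})\le|A^{t'}\nu_t|\ls\|A^t\|^{-1}$. Summing, $\ang(\nu_t,\nu_{t'})\ls e^{-2(1-\eta)t}$ for $t\le t'\le\tau$. This gives the first part of (a). The second follows from $\det A^t=1$. Evaluating on the singular vectors of $(A^t)^{-1}$, we also get
\begin{equation}\label{e.prop}
\|A^{t'}(A^t)^{-1}\|\ls e^{4\eta t}\|A^{t'}\|/\|A^t\| .
\end{equation}
Part (b) follows from \eqref{e.prop}, Gronwall's inequality and the identity
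\[
B^{(j)}-A^{(j)}=\sum_{i<j}A^{(j)}(A^{(i+1)})^{-1}(B_i-A_i)B^{(i)} .
\]
For (c), suppose $|v_i|\le Ld\|A^{(i)}\|$ for $i<j$. Variation of constants and \eqref{e.prop} give $|v_j|\ls d\|A^{(j)}\|(1+L^2de^{(1+6\eta)t_j})$. This closes the induction for a large fixed $L$, and bounds $\Delta_j$. It follows that $\|B_j-A_j\|\ls de^{(1+6\eta)t_j}+d'$ for \emph{all} $j$, since this is trivial when the right side is not small. Finally, the increments of $\det(A^{(j)}\nu_\tau,B^{(j)}\nu')$ are $O(\|B_j-A_j\|e^{-1.9t_j})$, and its last value is $O(e^{-1.9\tau})$.
\end{proof}

\subsection{Choice of the orbit segments}

Put $I=\lceil\delta^{-7\kappa}\rceil$ and $n=(1-\kappa)\log(1/\delta)$.

\begin{lemma}\label{l.sample}
For small $\delta$ there are $x_1,\dots,x_I\in E$ with these properties.
\begin{itemize}
\item[(S1)] For $|t|\le n+2$, the set $f^tB(x_i,\delta^{1-\kappa/4})$ is at distance at least $2\delta^{0.01}$ from $\CC(x_j)$, unless $i=j$ and $t\in(-1,m+1)$.
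\item[(S2)] No point of $M$ is within $\delta^{0.6}$ of three of the arcs $\pi\CC(x_i)$.
\item[(S3)] A ball of radius $r\in[\delta^{2\kappa},\delta^{\kappa/4}]$ contains at most $K_*Ir^3/\mu(Z)$ of the points $f^n(\pm x_i)$.
\item[(S4)] Both $f^{\pm n}x_i$ belong to $E$ for at least $0.9I$ indices.
\end{itemize}
\end{lemma}

\begin{proof}
Choose the points independently, with law $\mu|_E/\mu(E)$. By Lemma~\ref{l.comp} with $u=0$, we have $\|Df^t\|\ls e^{(1+\eta)|t|}$ on $B(x_i,3\delta^{1-\kappa/4})$ for $|t|\le n+2$. So the sets in (S1) have diameter at most $\delta^{\kappa/2}$, and (E2) settles the case $i=j$.

Project one of these sets along the flow to a local transversal. The projection lies in the image of a disk under the holonomy, which has area at most $\delta^{1.9}$ and perimeter $O(1)$. An $O(\delta^{0.01})$-neighborhood of it has area $O(\delta^{0.01})$. Hence (S1) fails with probability $O(I^2n\delta^{0.01})=o(1)$.

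A given disk of radius $2\delta^{0.6}$ meets $\pi\CC(x_i)$ with probability $O(\delta^{0.6})$. Hence (S2) fails with probability $O(\delta^{-1.2}I^3\delta^{1.8})=o(1)$. Since $Ir^3\ge\delta^{-\kappa}$, (S3) follows from Chernoff's bound applied to polynomially many balls. Property (S4) follows from the law of large numbers.
\end{proof}

Fix these points and let $\CC=\bigcup_i\CC(x_i)$. Choose $a_i\in[-2,-1]$ and $b_i\in[m+1,m+2]$ such that $x_i^-=f^{a_i}x_i$ and $x_i^+=f^{b_i}x_i$ project to the skeleton. Let $\sigma_i(p,q)$ be the forward unit vector of slope $q$ at the point $(t,y)=(0,p)$ of the $i$-th box. Near $x_i^-$ we use the coordinates $(p,q,s)\mapsto f^{a_i+s}\sigma_i(p,q)$. We call $z=(p,q)$ a \emph{label}, and let $Q_i=[-\delta,\delta]^2$ be the $i$-th square of labels. Set
\[
z^-=f^{a_i}\sigma_i(z),\quad F_u=f_u^{b_i-a_i},\quad z^+=F_u(z^-),\quad
\Res=\bigcup_i\pm\sigma_i([-2\delta,2\delta]^2).
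\]

\begin{definition}
A point of $S$ is \emph{$(C,\tau)$-regular} for $u$ if it is $(C,\tau)$-pinched and its $f_u$-orbit stays
\begin{itemize}
\item[(R1)] at distance at least $\delta/C$ from $\Res$ for $0\le t\le\tau$;
\item[(R2)] at distance at least $\delta^{0.01}/C$ from $\CC$ for $0\le t\le\min(\tau,\log^2\delta)$.
\end{itemize}
A label $z$ is $(C,\tau)$-regular if $z^+$ and $-z^-$ are. In that case put $\nu^+=\nu(z^+,\tau)$ and $\nu^-=\nu(z^-,-\tau)$. The \emph{mismatch} of $z$ is $\theta_u(z,\tau)=|\omega(DF_u\nu^-,\nu^+)|$.
\end{definition}

\begin{definition}
A smooth function $u$ is \emph{tame} if it vanishes within $3\rho$ of the skeleton, $\|u\|_2<\eps_0$, $\|u\|_1\ls\delta^{0.6}$, and the following hold.
\begin{itemize}
\item[(T1)] Along free segments at distance at least $\delta^{1.005}$ from $\Res$, $\|D^2f_u^t\|\ls\delta^{-1}$.
\item[(T2)] Along free segments at distance at least $\delta^{0.015}$ from $\CC$,
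\[
\dist(f_u^t,f^t)\ls\delta^{1.7},\qquad\|Df_u^t-Df^t\|\ls\delta,\qquad\|D^2f_u^t\|\ls1 .
\]
\item[(T3)] $\dist(F_ux_i^-,x_i^+)\ls\delta^{1.7}$, and $DF_u(z^-)$ has oscillation $o(1)$ for $z\in Q_i$.
\end{itemize}
In (T1) and (T2), $t$ is the length of the segment, and the maps are evaluated at its initial point.
\end{definition}

\section{Construction of perturbations along orbit segments}

This section is devoted to the following statement, from which Proposition~\ref{p.main} is derived in section~\ref{s.proof}.

\begin{mainlemma}
Let $C\ge1$. For every small $\delta$ and every $T\ge\log^2\delta$ there are a tame function $u$, a time $\tau\in[T/3,T/2]$, and sets $W_i\subset Q_i$ of relative area $1-o(1)$, such that
\[
\theta_u(z,\tau)\le e^{-1.6\tau}\quad\text{for every $(C,\tau)$-regular label }z\in W_i .
\]
The constants in the definition of tameness do not depend on $C$ or $T$.
\end{mainlemma}

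We first place a thin lens along each core, which reduces the mismatch to $O(\delta)$. We then cut $Q_i$ into cells of side $\ell$ and cancel the mismatch at one point of each cell, using a shear that is constant on most of the cell. The contracted directions are Lipschitz, so the remaining mismatch is $O(\ell)$, and we repeat with smaller cells. Prescribing a derivative off a small set in this way recalls Alberti's theorem \cite{Alberti}. Each shear is produced by a conformal factor supported in a tube, and about $\delta/\ell$ of these tubes overlap. Random phases keep their sum $C^2$-small.

\subsection{Tame perturbations}

\begin{lemma}\label{l.tame}
Let $u$ be tame.
\begin{itemize}
\item[(a)] Let $z,z'\in S$ be $(C,\tau)$-regular and project within $\rho$ of the skeleton. Take times $t_j$, $j\ge1$, at which the orbit of $z$ is over the skeleton. The two orbits satisfy the hypotheses of Lemma~\ref{l.comp}(c) with $d=\dist(z,z')$ and $d'=0$. Hence
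\[
\ang(\nu(z,\tau),\nu(z',\tau))\ls\dist(z,z')+e^{-1.9\tau}.
\]
\item[(b)] For every $z\in Q_i$, the point $z^+$ is $(O(1),n+2-b_i)$-regular. If $0\le t\le n+2-b_i$ and $f^tx_i^+$ is over the skeleton, then
\[
A_u^t(z^+)=A^t(x_i^+)+o(\|A^t(x_i^+)\|),\qquad
\dist(f_u^tF_ux_i^-,f^tx_i^+)\ls\delta^{1.7}\|A^t(x_i^+)\| .
\]
If $z^+$ is $(C,\tau)$-pinched with $\tau\ge0.6\log(1/\delta)$, then $\ang(\nu^+,E^s(x_i^+))\ls\delta$. The corresponding statements hold backwards for $z^-$, $\nu^-$ and $E^u(x_i^-)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) We may assume $|v_j|$ small, so that both steps are free. Suppose $t_{j+1}\le\log^2\delta$. If $|v_j|\le\delta^{0.02}$, use the second derivative bound of (T2) between the two points. Otherwise use (T2) at the two points to replace $f_u$ by the smooth flow $f$. At later times, use (T1) if $|v_j|\le\delta^{1.01}$, and the bound on first derivatives otherwise. This gives the required inequalities with the factor $\delta^{-2}\ls e^{\eta t_j}$.

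(b) By (T3), $\dist(z^+,x_i^+)\ls\delta$. First compare the $f$-orbits of these two points by Lemma~\ref{l.comp}, with $d=\delta$. Then compare the $f$-orbit and the $f_u$-orbit of $z^+$, with $d=\delta^{1.7}$ and $d'=\delta$. Inductively they stay $O(\delta^{0.6})$-close, so (S1) allows us to use (T2) at each step. For $z=0$ we may take $d=\delta^{1.7}$ in both comparisons. The angle estimate is Lemma~\ref{l.comp}(c) at time $0.6\log(1/\delta)$.
\end{proof}

\subsection{The effect of a conformal factor}

For a function $G$ on $S$, let $\nabla G$ be the section of $\xi$ defined by $e^u\omega(v,\nabla G)=dG(v)$ for $v\in\xi$. Given $u,w$ with bounded $C^2$ norms and $0\le t\ls1$, put
\[
h_t=f_u^{-t}\circ f_{u+w}^t,\qquad G_t=\int_0^tw\circ\pi\circ f_u^s\,ds .
\]

\begin{lemma}\label{l.var}
Suppose that $\|w\|_1$ is small, and that the orbits of $z$ under $f_u$ and $f_{u+w}$ spend time at most $t_w$ over $\supp w$. Then $\sup_{s\le t}|h_sz-z|\ls t_w\|w\|_1$, and in a chart
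\[
|h_tz-z-\nabla G_t(z)|\ls t_w\Big(\|w\|_0+(\|w\|_2+\|u\|_3\|w\|_1)\sup_{s\le t}|h_sz-z|\Big).
\]
\end{lemma}

\begin{proof}
The isotopy $h_s$ is generated by $Y_s=(f_u^s)^*(X_{u+w}-X_u)$. This field has size $O(\|w\|_1)$ and Lipschitz constant $O(\|w\|_2+\|u\|_3\|w\|_1)$. Both $Y_s(z)$ and $Y_s(h_sz)$ vanish outside a set of times of measure $2t_w$. Since $X_{u+w}-X_u=e^{-u}(Hw)V+O(|w|)$, the invariance of $e^u\omega$ gives $\int_0^tY_s(z)\,ds=\nabla G_t(z)+O(t_w\|w\|_0)$.
\end{proof}

\begin{lemma}\label{l.cross}
Let $(t(s),\zeta(s))$ be a curve defined on an interval of bounded length, with $|\dot t|\ls1$ and $|\ddot\zeta|\ls|\zeta|+|\dot\zeta|$. Put $v=\ell+\max(|\zeta|+|\dot\zeta|)$. The curve spends time $O(\ell/v)$ in a strip $|\zeta|\ls\ell$. If $P(t,\zeta)$ is supported in this strip, vanishes near the ends of the curve, and satisfies $|P|+|\partial_tP|+\ell|\partial_\zeta P|\ls\ell$, then $|\int\partial_\zeta P\,ds|\ls(\ell/v)^2$.
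\end{lemma}

\begin{proof}
We may assume $v/\ell$ large. By Gronwall's inequality $|\zeta|+|\dot\zeta|\asymp v$. So $|\dot\zeta|\asymp v$ in the strip and $|\ddot\zeta|\ls v$, and there are $O(1)$ crossings. Integration by parts gives $\int\partial_\zeta P\,ds=\int(P\ddot\zeta/\dot\zeta^2-\dot t\,\partial_tP/\dot\zeta)\,ds$. The last integrand is $O(\ell/v)$.
\end{proof}

\subsection{Sending $E^u$ close to $E^s$}

We change the curvature in thin tubes, as in the Riemannian Franks lemma \cite{CP}. With $\delta_1=\delta^{0.6}$, define the \emph{lenses} and their sum by
\[
u^{(i)}(t,y)=\chi_{x_i}(t)\,\delta_1^2\,\psi(y/\delta_1),\qquad u_0=\sum_iu^{(i)} .
\]
By (S2) and (E3), $\|u_0\|_2<\eps_0/2$ and $\|u_0\|_j\ls\delta_1^{2-j}$ for $j\le N$.

\begin{lemma}\label{l.lens}
The function $u_0$ is tame, and $\|D^2F_{u_0}\|\ls1$ on $B(x_i^-,\delta^{0.7})$. If $\tau\ge0.6\log(1/\delta)$, every $(C,\tau)$-regular label in $Q_i$ has mismatch $O(\delta)$.
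\end{lemma}

\begin{proof}
Let $u$ be $0$ or one lens, and let $w=u_0-u$. Consider a segment of bounded length, with ends near the skeleton, at distance at least $\delta^{0.02}$ from the cores of the lenses in $w$. Lemma~\ref{l.cross} applies to each passage near these lenses, with $\zeta=y$, $\ell=\delta_1$ and $v\gtrsim\delta^{0.02}$. It gives
\begin{equation}\label{e.time}
t_w\ls I\delta^{0.58}\le\delta^{0.579},\qquad |G_t|\ls I\delta_1^4\delta^{-0.04}\le\delta^{2.35}.
\end{equation}
Suppose now that the distance is at least $\delta^{0.016}$. By \eqref{e.int} and Lemma~\ref{l.var}, $|h_t-\id|\ls\delta^{1.74}$ nearby. Using \eqref{e.int} again, $|D^j(h_t-\id)|\ls\delta^{1.7-0.6j}$ for $j\le2$. The case $u=0$ proves (T2). Property (T1) follows from $\|u_0\|_3\ls\delta^{-0.6}$.

Now take $u=u^{(i)}$. Along orbits starting $O(\delta^{0.7})$-close to $x_i^-$ we have $u=-\chi_{x_i}(t)y^2/2$, so $F_u$ has bounded $C^2$ norm there. The geodesic of $x_i$ is unchanged, and the curvature along it becomes $K+\chi_{x_i}$. Thus $F_ux_i^-=x_i^+$ and $DF_uE^u(x_i^-)=E^s(x_i^+)$. By (S1), the previous estimate applies to $F_u^{-1}F_{u_0}$. Together with Lemma~\ref{l.tame}(b), this gives the remaining assertions.
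\end{proof}

\subsection{A model shear}

\begin{lemma}\label{l.model}
There is $\beta>0$ such that, for each small $\ell$, there are random smooth functions $\tilde U,\Gamma$ on $\RR^2$, with $C^{N+1}$ norms at most $\ell^{-\gamma}$, having these properties.
\begin{itemize}
\item[(i)] $\tilde U(t,y)$ is supported in $\{|t|\le\rho/4,\ |y|\le3\}$ and has zero expectation.
\item[(ii)] $\Gamma$ is supported in $(0,1)^2$. With $U=\partial_y\tilde U$, we have $|\int U(t,p+tq)\,dt-\Gamma(p,q)|\le\ell$ for all $p,q$.
\item[(iii)] There are disjoint rectangles in $(0,1)^2$, called \emph{plateaus}, on each of which $\Gamma=(p-\mathrm{const})^2/2$. Their total area is at least $1-\ell^\beta$. Their sides, and their distances to the boundary of the square, are at least $\ell^\gamma$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix an integer $d\ge4+3N/\gamma$, and put $\alpha=\ell^{\gamma/(3N)}$, $\varsigma=\alpha^{1/d}$. Take $\varphi\in C_c^\infty(0,1)$ equal to $1$ on $[\varsigma,1-\varsigma]$, with $\|\varphi\|_j\ls\varsigma^{-j}$. Let $R_0$ be $\alpha$-periodic and equal to $\varphi(p/\alpha)p^{d+2}/(d+2)!$ on $[0,\alpha]$, and let $\bar R_0$ be its mean. For $p_0$ uniformly distributed in $[0,\alpha]$, set
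\[
R(p)=\varphi(p)\big(R_0(p+p_0)-\bar R_0\big),\qquad\Gamma(p,q)=R^{(d)}(p)\varphi(q).
\]
Then $R$ has zero expectation and $\|R\|_j\ls\alpha^{d+2}(\varsigma\alpha)^{-j}$. Property (iii) holds, with a loss of area $O(\varsigma)$.

We now use the inversion formula for the Radon transform. Let $R_1$ be the image of $R$ under the Fourier multiplier $|\xi|/2\pi$, so that $\|R_1\|_j\ls\|R\|_{j+2}$. Define
\[
\tilde U_0(t,y)=\int R_1^{(d-1)}(y-tq)\varphi(q)\,dq,\qquad U_0=\partial_y\tilde U_0 .
\]
The Fourier transform of $U_0$ in $y$ is $\frac{|\xi|}{2\pi}\widehat{R^{(d)}}(\xi)\hat\varphi(t\xi)$. Therefore $\int U_0(t,p+tq)\,dt=\Gamma(p,q)$ exactly.

For $|t|\ge\rho/8$, integrating by parts in $q$ until no derivative falls on $R_1$ gives $|\tilde U_0|+|U_0|\ls t^{-2}\varsigma^{-d}\|R_1\|_0\ls t^{-2}\alpha^{d-3}$. For $|t|\le\rho$ and $|y|\ge2$ both functions are $O(\|R\|_0)$, because the kernel of the multiplier is smooth away from the origin. Let $\tilde U$ be $\tilde U_0$ times a fixed cutoff, supported as in (i) and equal to $1$ on $\{|t|\le\rho/8,\ |y|\le2\}$. The error in (ii) is $O(\alpha^{d-3})=o(\ell)$. The $C^{N+1}$ norms are $O(\alpha^{-2N-5})=o(\ell^{-\gamma})$.
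\end{proof}

\subsection{Realizing many shears at once}

Let $\ell\le\delta^{1.01}$; note that $I\le\ell^{-\gamma}$. A smooth function $u$ is \emph{admissible at scale $\ell$} if $u-u_0$ is supported in the boxes and
\[
\|u-u_0\|_j\le\delta^{2.3-j}\ \ (j\le2),\qquad\|u\|_3\le\ell^{-0.6},\qquad\|u\|_N\le\ell^{2-N}.
\]

\begin{lemma}\label{l.step}
Let $u$ be admissible at scale $\ell$. In each $Q_i$, let non-overlapping cells $c=z_c+[0,\ell]^2$ and numbers $|\eps_c|\ls\ell^{0.99}$ be given. There are realizations $\Gamma_c$ of $\Gamma$ and a smooth $w$, supported in the boxes, such that
\[
\|w\|_j\le\ell^{2.4-j}\ \ (j\le3),\qquad\|w\|_N\le\ell^{1-N},
\]
and such that $h_t=f_u^{-t}f_{u+w}^t$ satisfies the following for $j=0,1,2$.
\begin{itemize}
\item[(i)] $|D^j(h_t-\id)|\le\ell^{2.01-j}$ for free $f_u$-segments at distance at least $\ell$ from $\Res$.
\item[(ii)] For $t=b_i-a_i$, we have $|D^j(h_t-\id-\nabla\bar G)|\le\ell^{2.01-j}$ on $Q_i\times[-\delta,\delta]$, where
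\[
\bar G(z,s)=\sum_{c\subset Q_i}\eps_c\ell^2\,\Gamma_c\big((z-z_c)/\ell\big).
\]
\end{itemize}
\end{lemma}

\begin{proof}
\emph{The tubes.} The $f_u$-orbit with label $|z|\le\delta^{0.9}$ crosses the $i$-th box along a graph $y(t;z)$. By \eqref{e.time} and admissibility, $(y,y')(0)=z+o(\delta)$. For the same reason, its linearized equation is $L^1$-close in time to the unperturbed one. So $J_1=\partial_py$ and $J_2=\partial_qy$ are $C^1$-close to the Jacobi fields of $g_0$ with data $(1,0)$ and $(0,1)$ at $t=0$. Since $\rho$ is small, $J_1$ and $\Theta'$ are close to $1$, where $\Theta=J_2/J_1$. Second derivatives of $y$ in $z$ are $O(\ell^{-0.6})$.

For a cell $c$, evaluate $J_1,J_2,\Theta$ at $z_c$. Let $y_c=y(\cdot\,;z_c)$, and let $s_c(t)$ be arclength for $e^{2u}g_0$ along this graph. Take independent copies $(\tilde U_c,\Gamma_c)$ from Lemma~\ref{l.model}, and define
\[
w_c(t,y)=\eps_c\ell^2\,\frac{\Theta'(t)}{s_c'(t)}\,U_c\Big(\Theta(t),\frac{y-y_c(t)}{\ell J_1(t)}\Big),\qquad w=\sum_cw_c .
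\]
The $j$-th derivatives of $y_c$, $J_1$, $\Theta$ and $\Theta'/s_c'$ are $O(\ell^{1-j})$ for $1\le j\le N$. This follows by differentiating the geodesic equation, its linearization, and the equation for the Wronskian $J_1^2\Theta'$; only derivatives of $u$ of order at most $j$ occur. Thus $\|w_c\|_j\ls\ell^{2.99-\gamma-j}$. Since $J_1\asymp1$, a point lies in $O(1)$ supports for each row of cells, hence in $O(I/\ell)$ supports altogether. This gives $\|w\|_N\le\ell^{1-N}$ and $\|w\|_1\ls1$.

\emph{One passage.} An $f_u$-segment of bounded length makes $O(I)$ passages through boxes that reach their inner halves, where $w$ is supported. Fix one passage. For each cell $c$ of that box put $\zeta=y-y_c(t)$. The acceleration $\ddot\zeta$ is a uniformly Lipschitz function of the unit tangent vector, and it vanishes on both lifts of the graph of $y_c$. So Lemma~\ref{l.cross} applies; write $v_c$ for its number $v$. Cells with $v_c\le v$ have labels within $O(v)$ of each other. Therefore
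\begin{equation}\label{e.count}
\#\{c;\ v_c\le v\}\ls(v/\ell)^2 .
\end{equation}
By Lemma~\ref{l.cross}, the integral of $w_c$ over the passage is $O(\ell^{2.99-\gamma}\ell/v_c)$. If the passage is complete, then $U_c=\partial_y\tilde U_c$ improves this to $O(\ell^{2.99-\gamma}(\ell/v_c)^2)$.

Consider a complete passage, and call $c$ \emph{near} if $v_c\le\ell^{0.95}$. There are $O(\ell^{-0.1})$ near cells. If there is one, the geodesic, possibly reversed, has a label $z=(p,q)$ with $|z-z_c|\ls\ell^{0.95}$. Along it,
\[
\frac{\zeta}{\ell J_1}=\frac{p-p_c}{\ell}+\Theta\,\frac{q-q_c}{\ell}+O(\ell^{0.3}),\qquad
\frac{ds}{dt}=s_c'+O(\ell^{0.95}).
\]
Use $\Theta$ as the variable of integration and apply Lemma~\ref{l.model}(ii). A cell containing $z$ is near, so
\begin{equation}\label{e.near}
\sum_{c\text{ near}}\int w_c\,ds=\bar G(z)+O(\ell^{3.18}).
\end{equation}
If the segment misses $\Res$, then $z\notin Q_i$ and $\bar G(z)=0$. For the segments in (ii), (S1) and (E3) show that only the passage through the $i$-th box can have near cells.

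\emph{Cancellation.} By Hoeffding's inequality, a sum of independent centered variables bounded by numbers $m_c$ exceeds $\ell^{-\gamma}(\sum m_c^2)^{1/2}$ in modulus with probability at most $2\exp(-\ell^{-2\gamma}/2)$. From \eqref{e.count} we get
\[
\sum_c(\ell/v_c)^2\ls|\log\ell|,\qquad\sum_{c\text{ not near}}(\ell/v_c)^4\ls\ell^{0.1}.
\]
Apply the inequality to $w$ at a point, to all cells in a passage, and to the cells that are not near in a complete passage. For a fixed point or segment, outside an event of superpolynomially small probability, we obtain
\begin{equation}\label{e.three}
|w|\ls\ell^{2.48},\qquad|G_t|\ls\ell^{2.98},\qquad|G_t-\bar G|\ls\ell^{3.03}.
\end{equation}
The second bound concerns any segment of length at most $m+4$. The third uses \eqref{e.near}. It concerns free segments missing $\Res$, with $\bar G$ replaced by $0$, and the segments in (ii) starting in $[-2\delta,2\delta]^3$. All these functions have bounded Lipschitz constants. A union bound over $\ell^4$-nets therefore gives one realization for which \eqref{e.three} holds in all cases.

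\emph{Conclusion.} By \eqref{e.int}, we get the stated bounds for $w$, as well as $|\nabla G_s|\ls\ell^{1.97}$ for all $s\le t$. In Lemma~\ref{l.var} we have $\|w\|_2+\|u\|_3\|w\|_1\ls\ell^{0.4}$. Hence $\sup_s|h_s-\id|\ls\ell^{1.97}$, and then $h_t-\id=\nabla G_t+O(\ell^{2.37})$. The third bound in \eqref{e.three} and \eqref{e.int} now give $h_t-\id=\nabla\bar G+O(\ell^{2.028})$. One more application of \eqref{e.int} proves (i) and (ii).
\end{proof}

\subsection{Proof of the Main Lemma}

Put
\[
\ell_0=\delta^{1.01},\qquad\ell_{k+1}=\ell_k^{1.01},\qquad\tau_k=0.6\log(1/\ell_k),\qquad C^{(k)}=(1+2^{-k})C .
\]
We construct tame functions $u_k$, admissible at scale $\ell_k$, and unions of rectangles $W^k\subset\bigsqcup Q_i$. Writing $F_k=F_{u_k}$, we require:
\begin{itemize}
\item[(a$_k$)] $\|D^2F_k\|\ls1$ on $W^k\times[-\ell_k,\ell_k]$;
\item[(b$_k$)] $\theta_{u_k}(z,\tau_k)\le\ell_k^{0.99}$ for every $(C^{(k)},\tau_k)$-regular label $z\in W^k$.
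\end{itemize}
Lemma~\ref{l.lens} gives the case $k=0$, with $W^0=\bigsqcup Q_i$.

Given $u_k$, write $\ell=\ell_k$. Fill the rectangles of $W^k$ with cells of side $\ell$, losing a proportion $O(\ell^{0.008})$ of their area. Suppose that a cell $c$ contains a label $z_c^*$ that is $(C^{(k)},\tau_{k+1})$-regular for $u_k$. Let $\nu_c^\pm$ be its contracted vectors at time $\tau_{k+1}$. By (b$_k$) and Lemma~\ref{l.comp}(a), its mismatch at that time is $O(\ell^{0.99})$. By (E1) and Lemma~\ref{l.tame}(b), $|dp(\nu_c^-)|\asymp1$. Consequently $|\omega(DF_k\nabla p,\nu_c^+)|\asymp|\omega(\nabla p,\nu_c^-)|\asymp1$. So there is $\eps_c=O(\ell^{0.99})$ such that, at $z_c^*$,
\begin{equation}\label{e.solve}
\omega\Big(DF_k\big(\nu_c^-+\eps_c\,dp(\nu_c^-)\nabla p\big),\nu_c^+\Big)=0 .
\end{equation}
For the other cells put $\eps_c=0$. Apply Lemma~\ref{l.step}, set $u_{k+1}=u_k+w$, and let $W^{k+1}$ be the union of the rescaled plateaus.

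The bounds on $w$ make $u_{k+1}$ admissible at scale $\ell_{k+1}$. The map $f_{u_{k+1}}^t$ is $f_{u_0}^t$ composed with the maps $h_t$ of the successive steps. The errors in Lemma~\ref{l.step} are summable over these steps, so $u_{k+1}$ is tame with uniform constants.

We have $F_{k+1}=F_k\circ h$, where $h=h_{b_i-a_i}$. Over a plateau of $c$, Lemma~\ref{l.step}(ii) gives
\begin{equation}\label{e.shear}
|h-\id|\ls\ell^{1.99},\qquad Dh=\mathrm{Id}+\eps_c\nabla p\otimes dp+O(\ell^{1.01}),\qquad\|D^2h\|\ls\ell^{0.01}.
\end{equation}
In particular, $h$ sends the plateau times $[-\ell_{k+1},\ell_{k+1}]$ into $c\times[-\ell,\ell]$. The bound in (a$_k$) is thus multiplied by $1+O(\ell^{0.99})$ and increased by $O(\ell^{0.01})$. This proves (a$_{k+1}$), uniformly in $k$.

Now let $z\in W^{k+1}\cap c$ be $(C^{(k+1)},\tau_{k+1})$-regular for $u_{k+1}$. Compare the $u_{k+1}$-orbit of $F_{k+1}z^-$ with the $u_k$-orbit of $F_kz^-$. By Lemma~\ref{l.step}(i), (T1) and (T2), Lemma~\ref{l.comp}(c) applies inductively with $d=\ell^{1.9}$ and $d'=\ell$. Up to time $\tau_{k+1}=0.606\log(1/\ell)$, the orbits stay $O(\ell^{1.29})$-close. The norms of their cocycles agree up to a factor $1+O(\ell^{0.4})$. This also holds between the times $t_j$, since the curvatures along the two orbits differ by $O(\|w\|_2+\|u_k\|_3\ell^{1.29})$. The same comparison applies backwards.

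Since $\ell^{0.4}=o(2^{-k})$ and $\ell^{1.29}=o(2^{-k}\delta)$, the label $z$ is $(C^{(k)},\tau_{k+1})$-regular for $u_k$. So $z_c^*$ exists. By Lemmas~\ref{l.comp}(c) and \ref{l.tame}(a), the contracted vectors of $z$ for $u_{k+1}$ are $\nu_c^\pm+O(\ell)$, up to sign. By (a$_k$), $DF_k$ oscillates by $O(\ell)$ on $c\times[-\ell,\ell]$. Hence \eqref{e.solve} and \eqref{e.shear} give
\[
\theta_{u_{k+1}}(z,\tau_{k+1})=O(\ell)\le\ell^{0.9999}=\ell_{k+1}^{0.99},
\]
which is (b$_{k+1}$).

Stop at an index with $\tau_k\in[T/3,T/2]$. We have $\ell_k^{0.99}=e^{-1.65\tau_k}$, and the proportion of $Q_i$ that has been lost is $O(\sum_j(\ell_j^\beta+\ell_j^{0.008}))=o(1)$. \qed

\section{Proof of Theorem A}\label{s.proof}

It remains to prove Proposition~\ref{p.main}. Let $c_0>0$ be a small number, depending only on $K_0$, and put
\[
T=\frac{c_0\,\mu(Z)}{I\delta^2}.
\]
Take $u,\tau,W_i$ from the Main Lemma, with the constant $C$ of Lemma~\ref{l.dens} below. That constant is the same for all tame $u$, so there is no circularity. Write $\mathcal E=\mathcal E(e^{2u}g_0,g_0,C_0)$, and suppose for a contradiction that $\mu(\mathcal E)<c_0\mu(Z)/10$. The invariant measure $e^{2u}\mu$ is $(1+o(1))\mu$.

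\subsection{First step. Most points of $Z$ are regular}

Let $\mathcal B$ be the set of points that are not $(C_0,\infty)$-pinched for $u$, or whose orbit comes within $\delta$ of $\Res$ during $[0,T+1]$. Points of $Z\setminus\mathcal E$ are $(C_0,\infty)$-pinched. The flux through the $\delta$-neighborhood of $\Res$ is at most $(72+o(1))I\delta^2$. Hence
\begin{equation}\label{e.bad}
\mu(\mathcal B\cap Z)\le100\,c_0\,\mu(Z).
\end{equation}
Let $\mathcal N$ be the set of points whose orbit comes within $2\delta^{0.01}$ of $\CC$ during $[0,\log^2\delta]$. Then
\begin{equation}\label{e.N}
\mu(\mathcal N)\ls I\delta^{0.02}\log^2\delta\le\delta^{0.019}.
\end{equation}
If $x\notin\mathcal B$, $0\le t\le1$ and $f_u^tx\notin\mathcal N$, then $f_u^tx$ is $(C_1,T)$-regular, with $C_1=K_*C_0$.

\subsection{Second step. Most labels are regular}

The squares $Q_i$ are far too small for \eqref{e.bad} to apply directly. We expand them, and then slide along contracted curves.

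\begin{lemma}\label{l.dens}
There is $C$, independent of $\delta$ and of the tame function $u$, with the following property. If $y_i=f^nx_i\in E$, then for some $r_i\in[\delta^{2\kappa},\delta^{\kappa/2}]$, the proportion of $z\in Q_i$ for which $z^+$ is not $(C,T)$-regular is at most
\[
K_*\,r_i^{-3}\mu\big(\mathcal B\cap B(y_i,r_i)\big)+o(1).
\]
\end{lemma}

\begin{proof}
Choose $n'\in[n,n+1]$ with $y=f^{n'}x_i$ over the skeleton. Let $v_1\in E^u(y)$ and $v_2\in E^s(y)$ be unit vectors. By (E1), $\vartheta=\sin\ang(v_1,v_2)\gtrsim1$. Put $\Pi(z)=f_u^{n'-b_i}z^+$. By (T3) and Lemma~\ref{l.tame}(b), there is a linear form $l$ with $|l|\asymp\|A^n(x_i)\|$ such that, in a normal chart at $y$,
\[
D\Pi=v_1\otimes l+o(|l|)\ \text{ on }Q_i,\qquad\Pi(0)=o(\delta|l|).
\]
Let $r=\vartheta\max_{Q_i}|l|$, so that $\delta^{\kappa+\eta}\ls r\ls\delta^{\kappa-\eta}$. Exchanging the names of $p$ and $q$ if needed, we have $\vartheta|l(\partial_p)|\ge r/(2\delta)$.

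Let $C_2=K_*C_1$ with $K_*$ large, and consider the $(C_2,T)$-regular points in $B(y,\delta^{\kappa/2})$. At these points $\nu(\cdot,T)=v_2+o(1)$, up to sign. This follows by comparing their orbits with the $f$-orbit of $y$ up to time $\log(1/\delta)$, using (T2) and Lemma~\ref{l.comp}(c). By Lemma~\ref{l.tame}(a), the angle function $\alpha$ of $\nu(\cdot,T)$ is Lipschitz on this set, with a constant $L\ls1$, up to an error $O(e^{-1.9T})$. The function $\inf_{x'}(\alpha(x')+L\dist(\cdot,x'))$ then defines a Lipschitz unit section $\tilde\nu=v_2+o(1)$ of $\xi$ on the ball. It agrees with $\nu(\cdot,T)$ at regular points up to the same error. If there are no regular points, take a constant angle.

Let $\phi^s$ be the flow of $\tilde\nu$. For fixed $q$, define
\[
\Psi(p,t,s)=\phi^sf_u^t\,\Pi(p,q),\qquad|p|\le\delta,\quad|t|\le r,\quad|s|\le2r/\vartheta .
\]
We call the $s$-curves \emph{leaves}. After rescaling $p$ by $|l|$, the map $\Psi$ differs from the affine map $l(p,q)v_1+tX+sv_2$ by a map of size $o(r)$ and Lipschitz constant $o(1)$. So $\Psi$ is injective, with Jacobian at least $r/(3\delta)$. The part of a leaf where $|s+l(p,q)\langle v_1,v_2\rangle|\le r$ lies in $B(y,2r)$; call it the \emph{window}.

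Call a leaf \emph{exceptional} if it meets $\mathcal N$ in length at least $\delta^{0.011}$. By \eqref{e.N}, the exceptional leaves form a proportion $O(\delta^{0.008}r^{-2})=o(1)$.

\begin{claim}
If a non-exceptional leaf contains a $(C_1,T)$-regular point $x\notin\mathcal N$, then all its points are $(C_2,T)$-regular.
\end{claim}

Consider the maximal closed arc of $(C_2,T)$-regular points around $x$. On it, Lemma~\ref{l.comp}(a) gives
\[
|A_u^t\tilde\nu|\ls e^{-(1-3\eta)t}+e^{-1.9T}e^{(1+\eta)t}\ls e^{-t/2},\qquad 0\le t\le T .
\]
So its image at time $t$ has length $O(re^{-t/2})$. By Lemmas~\ref{l.tame}(a) and \ref{l.comp}(b), the norms of the cocycle on the arc agree with those at $x$ up to a factor $1+o(1)$ at the times $t_j$. Hence the pinching inequalities with constant $C_2$ are strict on the arc. So is (R1): use (R2) for $t\le\log^2\delta$, and the contraction afterwards. If the arc ended inside the leaf, equality would hold in (R2) at its endpoint. The contraction and $x\notin\mathcal N$ would then give a subarc of length $\gtrsim\delta^{0.01}$ contained in $\mathcal N$. This proves the claim.

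If $f_u^t\Pi(z)$ is $(C_2,T)$-regular, then $z^+$ is $(C,T)$-regular for a suitable constant $C$. Indeed, the initial part of its orbit is regular by Lemma~\ref{l.tame}(b). At the junction, the incoming expanded direction is $v_1+o(1)$ and the outgoing contracted direction is $v_2+o(1)$. So the norms of the two parts multiply, up to a bounded factor.

Thus, if $z^+$ is not $(C,T)$-regular, the window of every non-exceptional leaf with label $z$ lies in $\mathcal N\cup f_u^{n'-n}(\mathcal B)$. Integrating the Jacobian over these windows, we find that the proportion of such $p$ is at most
\[
K_*r^{-3}\mu\big(B(y,2r)\cap f_u^{n'-n}\mathcal B\big)+o(1).
\]
Finally $f_u^{n-n'}B(y,2r)\subset B(y_i,r_i)$ with $r_i=K_*r$. Integration in $q$ completes the proof.
\end{proof}

Consider the indices with $y_i\in E$ for which the proportion in Lemma~\ref{l.dens} exceeds $1/5$. By the density condition in (E1), they satisfy $\mu(\mathcal B\cap Z\cap B(y_i,r_i))\ge r_i^3/K_*$. Choose a disjoint subfamily of these balls whose triples cover all of them. By (S3) and \eqref{e.bad}, the number of such indices is at most
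\[
K_*I\,\mu(\mathcal B\cap Z)/\mu(Z)\le K_*c_0I .
\]
We fix $c_0$ so that this is at most $I/10$. The same argument applies to the points $-z^-$, with $f^n(-x_i)$ in place of $y_i$.

By (S4), there remain at least $0.7I$ indices for which at least half of $Q_i$ consists of $(C,T)$-regular labels lying in $W_i$. The set $\mathcal G$ of these labels has total area at least $I\delta^2$.

\subsection{Third step. Cancellation of the growth along a tower}

Consider the tower
\[
\mathcal T=\{f_u^{-t}z^-;\ z\in\mathcal G,\ T/8\le t\le T/4\}.
\]
Its parametrization is injective. Indeed, suppose $f_u^{-s}z^-=z'^-$ with $0\le s\le T/8$. The orbit of $z'^-$ meets $\Res$ within time $3$, so (R1) for $-z^-$ forces $s<3$. Then (S1) shows that $z$ and $z'$ lie in the same square. Since (E2) excludes almost periodic segments of bounded length, $s=o(1)$. The flow box coordinates now give $s=0$ and $z=z'$. It follows that
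\[
\mu(\mathcal T)\ge(1-o(1))\,I\delta^2T/8>c_0\,\mu(Z)/10 .
\]

Let $x=f_u^{-t}z^-\in\mathcal T$. On one hand,
\begin{equation}\label{e.up}
\|A_u^t(x)\|=\|A_u^{-t}(z^-)\|\gtrsim e^{(1-\eta)t}.
\end{equation}
On the other hand, the Main Lemma gives $\theta_u(z,\tau)\le e^{-2t}$. By Lemma~\ref{l.comp}(a), the angle between $DF_u\,\nu(z^-,-t)$ and $\nu(z^+,t)$ is therefore $O(e^{-1.9t})$. Write
\[
A_u^{2t+b_i-a_i}(x)=A_u^t(z^+)\cdot DF_u(z^-)|_\xi\cdot A_u^{-t}(z^-)^{-1},
\]
and express the two outer factors in their singular bases. The only entry containing the product of their norms also contains the sine of that angle. Hence
\begin{equation}\label{e.down}
\|A_u^{2t+b_i-a_i}(x)\|\ls e^{2(1+\eta)t}e^{-1.9t}+e^{2\eta t}\ls e^{0.2t}.
\end{equation}
For small $\delta$, no value of $\lambda(x)$ is compatible with \eqref{e.up}, \eqref{e.down} and $x\notin\mathcal E$. So $\mathcal T\subset\mathcal E$ up to a null set, contrary to our assumption on $\mu(\mathcal E)$. Proposition~\ref{p.main} follows, with $c=c_0/10$, and with it Theorem~A. \qed

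\section{Generic dichotomy for conformal classes and potentials}

\begin{proof}[Proof of Theorem B]
Restrict $\mathrm L$ to the Baire space $\{e^{2u}g_1;\ u\in C^2(M)\}$, in which smooth metrics are dense. Proposition~\ref{p.cont} holds there with the same proof, and the perturbation in Proposition~\ref{p.main} stays in this space. The argument following Proposition~\ref{p.main} gives the first assertion.

The map $\mathcal V\mapsto u=\frac12\log(2(e_0-\mathcal V))$ is a homeomorphism from $\{\max\mathcal V<e_0\}$ onto $C^2(M)$. By the Maupertuis principle, the Hamiltonian flow on the level $e_0$ is a time change of the geodesic flow of $e^{2u}g_1$, by a positive $C^2$ factor. Such a time change preserves the Anosov property, the class of the invariant volume, and the vanishing of the exponents.
\end{proof}

\end{document}
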